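\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}\newcommand{\Airy}{\mathrm{Airy}_\beta}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\title{Loop equations characterize $\Sine$ and $\Airy$ for every $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

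\begin{abstract}
For every $\beta>0$ we prove that the bulk and the edge hierarchies of microscopic loop equations have exactly one solution each, given by the $\Sine$ and the $\Airy$ point process. Bourgade and Huang established this for rational $\beta$ and conjectured it in general. As a consequence, approximate loop equations imply local universality at every inverse temperature.
\end{abstract}
\maketitle

\section{Introduction}

According to the universality conjecture of Wigner, Dyson and Mehta, the local eigenvalue statistics of a large random matrix depend only on a parameter $\beta$ and on the position in the spectrum. For general $\beta>0$ the limit is the $\Sine$ process in the bulk \cite{VV} and the $\Airy$ process at a regular edge \cite{RRV}. Most proofs of universality either analyze exact formulas or compare the model with a Gaussian one; see \cite{BEY1,BEY2,EY} for $\beta$-ensembles. A third possibility is to find identities that only the limit satisfies, as Stein's identity does for the normal law. The natural candidates are the \emph{loop equations}, which express integration by parts in terms of the Stieltjes transform \cite{Joh}. Their microscopic form no longer contains the potential, and in many models they can be verified approximately from a local law.

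\subsection{Main result}

Bourgade and Huang \cite{BH} recently proved that the microscopic loop equations determine $\Sine$ and $\Airy$ when $\beta$ is \emph{rational}. They derived bulk universality for Wigner matrices and for random regular graphs of growing degree from this characterization. Their proof studies ratios of characteristic polynomials with exponents $1$ and $\beta/2$, which solve a deformed Calogero--Moser system. The exponents have to balance, and this forces $\beta\in\mathbb Q$. The general case is stated as \cite[Conjecture 1.13]{BH}, and we know of no later work that removes the restriction.

Our main result (Theorem~\ref{thm:main} below) proves this conjecture, both in the bulk and at the edge. It also extends the convergence criteria of \cite{BH} to all $\beta>0$ (Corollary~\ref{cor:conv}).

Several related descriptions of these processes are known. The $\Sine$ process satisfies the Dobrushin--Lanford--Ruelle equations \cite{DHLM}, and it is the unique minimizer of a free energy among stationary processes \cite{EHL}. As pointed out in \cite{BH}, the variational result does not cover the edge, and solutions of the loop equations were not known to be minimizers. For $\beta=2$, the conditional measures of the sine process in growing intervals converge back to the sine process \cite{KM}. A dynamical characterization of the $\Airy$ line ensemble is given in \cite{HZ}.

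\subsection{Method and novelties}

Our scheme has a parallel in the work of Cipolloni, Erd\H os and Ji \cite{CEJ} on non-Hermitian matrices $A+X$ at critical points. They observe that the local statistics feel only a few parameters of the deformation $A$. They move the spectrum of $A$ along a path on which these parameters are held fixed by a finite-dimensional correction, and they show that the statistics have a negligible derivative along this path.

A solution of the loop equations comes with no deformation, so our first task is to produce one. We show that the hierarchy determines the law of any $K$ consecutive particles given all the others: it is a log-gas in the field of the frozen particles. The frozen configuration plays the role of $A$. The parameters to be held fixed are the affine part of this field at infinity and, in the bulk, the two endpoints of the window. We then join the frozen configurations of two arbitrary solutions by a path that respects these constraints. Unlike in \cite{CEJ}, neither end of the path has to be solvable, which is why the arithmetic nature of $\beta$ plays no role.

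Freezing particles and interpolating between boundary conditions goes back to \cite{BEY1,BEY2,EY}, where the resulting correlations are controlled by parabolic regularity for $\beta\ge1$. We need much less. At the edge the spacing tends to zero along the configuration, so the path is short in the supremum norm, and monotonicity of the log-gas suffices. In the bulk the path is not short, but the Brascamp--Lieb inequality controls \emph{averaged} gap statistics along it. To remove the averaging we prove that every solution is translation invariant. This is a statement of Mermin--Wagner type, and it follows from a short orthogonality argument.

The remaining input is a local law. That loop equations imply optimal concentration was discovered in \cite{BMP} and is also the first step of \cite{BH}. We include a proof of the form that we need.

\subsection{Notations}

We write $\kappa:=2/\beta-1$ and denote by $\|\cdot\|_q$ the $L^q$ norm of a random variable. For a measure $\mu$ we write $\mu(f):=\int f\,\dd\mu$. The relation $f\lesssim g$ means $f\le Cg$, where $C$ may depend on $\beta$ and on fixed test functions. Coordinatewise minima and maxima of vectors are denoted by $\wedge$ and $\vee$. Finally, $\gamma_k:=-(3\pi k/2)^{2/3}$.

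\section{Main result}

We follow the setup of \cite{BH}.

\begin{defn}
A \emph{Nevanlinna function} is a function on $\C\setminus\R$ of the form
\begin{equation}\label{eq:nev}
s(w)=b+cw+\int\Big(\frac1{x-w}-\frac{x}{1+x^2}\Big)\xi(\dd x),
\end{equation}
with $b\in\R$, $c\ge0$ and $\int(1+x^2)^{-1}\xi(\dd x)<\infty$. It is \emph{particle-generated} if $\xi=\sum_j\delta_{x_j}$, where multiple points are allowed.
\end{defn}

The two regimes are described by a polynomial $Q$, its square root $m$ with $\im m>0$ on the upper half plane, and the measure $\rho$ that represents $m$ as in \eqref{eq:nev}:
\[
\text{bulk: } Q=-1,\ m=\ii,\ \rho=\frac{\dd x}{\pi};\qquad
\text{edge: } Q=w,\ m=\sqrt w,\ \rho=\mathbf 1_{x<0}\frac{\sqrt{|x|}}{\pi}\dd x .
\]

\begin{defn}\label{def:loop}
Let $\nabla_w$ be the derivation on polynomials in the values of $s$ given by
\begin{equation}\label{eq:nabla}
\nabla_w s(w'):=-\partial_{w'}\frac{s(w)-s(w')}{w-w'}=-\sum_j\frac{1}{(x_j-w)(x_j-w')^2}.
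\end{equation}
A random particle-generated Nevanlinna function \emph{solves the bulk (or edge) hierarchy} if $s(w)$ has finite moments of all orders and
\begin{equation}\label{eq:loop}
\E\big[A(w)\Phi\big]=\frac2\beta\,\E\big[\nabla_w\Phi\big],\qquad A(w):=\kappa s'(w)+s(w)^2-Q(w),
\end{equation}
for all $p\ge1$, all $w,w_2,\dots,w_p\in\C\setminus\R$ and $\Phi=\prod_{j=2}^ps(w_j)$.
\end{defn}

These are \cite[Assumptions 1.4 and 1.10]{BH}. By \eqref{eq:nev} we have $|s(w)|\lesssim|s(\ii)|(1+|w|^2)/|\im w|$. Hence \eqref{eq:loop} can be differentiated in $w_j$, and $\Phi$ may be any polynomial in values of $s$ and of its derivatives.

\begin{thm}\label{thm:main}
Let $\beta>0$. The bulk hierarchy has exactly one solution in law, and its poles form the $\Sine$ process of intensity $1/\pi$. The edge hierarchy has exactly one solution in law, and its poles form the $\Airy$ process.
\end{thm}

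\begin{cor}\label{cor:conv}
Let $\beta>0$. Let $s_N$ be random particle-generated Nevanlinna functions, and let $\Omega_N$ be events with $\PP(\Omega_N)\to1$ such that $\mathbf 1_{\Omega_N}s_N(w)$ has finite moments. Assume that for every $p\ge1$, locally uniformly in $w_1,\dots,w_p\in\C\setminus\R$,
\begin{equation}\label{eq:approx}
\E\,\mathbf 1_{\Omega_N}\Big[A(w_1)\Phi-\frac2\beta\nabla_{w_1}\Phi\Big]=o(1)\Big(1+\E\,\mathbf 1_{\Omega_N}\max_{j\le p}|s_N(w_j)|^{p+1}\Big),
\end{equation}
where $A$ and $\Phi$ are formed from $s_N$ as in Definition~\ref{def:loop}. Then the poles of $s_N$ converge in law, in the vague topology, to $\Sine$ in the bulk case and to $\Airy$ in the edge case.
\end{cor}

\begin{rem}
A solution is not assumed to be simple, stationary (in the bulk) or bounded from above (at the edge). These properties are consequences of the hierarchy. The proof uses no result of \cite{BH}, so it is also a new proof for rational $\beta$.
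\end{rem}

\section{Universality along a deformation path}\label{sec:flow}

In this section we study $K$ particles in the field of a deterministic configuration.

\begin{defn}\label{def:def}
An \emph{edge deformation} is a strictly decreasing sequence $y=(y_k)_{k>K}$ with $\sup_k|y_k-\gamma_k|<\infty$. For $x\in I_y:=(y_{K+1},\infty)$ we set
\begin{equation}\label{eq:redge}
r_y(x):=\lim_{n\to\infty}\Big(\sum_{K<k\le n}\frac1{y_k-x}+\frac2\pi|\gamma_n|^{1/2}\Big).
\end{equation}
A \emph{bulk deformation} is a strictly increasing sequence $y=(y_k)_{k\in\Z\setminus[1,K]}$ with $y_k=ak+O(1+|k|^{1/2})$ for some $a>0$. For $x\in I_y:=(y_0,y_{K+1})$ we set
\begin{equation}\label{eq:rbulk}
r_y(x):=\lim_{n\to\infty}\sum_{|k|\le n,\ k\notin[1,K]}\frac1{y_k-x}.
\end{equation}
In both cases let $U_y'=r_y$. We denote by $\mu_y$ the probability measure on $K$-tuples in $I_y$, ordered in the same direction as $y$, with density proportional to $e^{-H_y}$, where
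\[
H_y(x):=-\beta\sum_{j<k}\log|x_j-x_k|+\beta\sum_jU_y(x_j).
\]
\end{defn}

The limit \eqref{eq:redge} exists because $\sum\gamma_k^{-2}<\infty$ and $\int_0^n\gamma_k^{-1}\dd k=-\frac2\pi|\gamma_n|^{1/2}$. In both cases $r_y'(x)=\sum_k(y_k-x)^{-2}>0$. At the edge $r_y(x)\to\infty$ as $x\to\infty$, since $\sum|\gamma_k|^{-1}=\infty$, so $\mu_y$ is well defined. The map $y\mapsto\mu_y$ commutes with translations, and in the bulk also with dilations.

The atoms $y$ determine a Nevanlinna function only up to an affine term. Formulas \eqref{eq:redge} and \eqref{eq:rbulk} fix this term at infinity. In other words, when the atoms move, the constant $b$ in \eqref{eq:nev} is corrected so that the field at infinity stays the same. Lemma~\ref{lem:rig} will show that every solution of the hierarchy has exactly this normalization.

For the bulk we fix
\[
\eps:=\frac1{100},\quad L:=\pi(K+1),\quad \psi(x):=\frac{\sqrt K}{\sqrt K+x}+\frac{\sqrt K}{\sqrt K+L-x},\quad S:=\sum_{j=1}^K\psi(x_j).
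\]

\begin{assump}[Deformation path]\label{ass:path}
The path $[0,1]\ni\theta\mapsto y(\theta)$ is affine and of one of the following two types.

\emph{(E)} It consists of edge deformations, and $\sup_k|\dot y_k|\le\delta$.

\emph{(B)} It consists of bulk deformations, $\mu_{y(0)}(S)\le K^{2/3}$, and for all $\theta$:
\begin{itemize}
\item[(i)] $y_0=0$ and $y_{K+1}=L$;
\item[(ii)] $|y_k-ak|\le(K+|k|)^\eps$ for all $k$, with $a=a(\theta)\in[3,4]$ affine in $\theta$;
\item[(iii)] $y_{-1}\le-K^{-\eps}$ and $y_{K+2}\ge L+K^{-\eps}$.
\end{itemize}
\end{assump}

\begin{thm}[Universality along the path]\label{thm:flow}
Write $\mu_\theta:=\mu_{y(\theta)}$.

In case (E), let $F:\R^K\to\R$ be bounded, increasing in each variable and $1$-Lipschitz for the supremum norm. Then $\theta\mapsto\mu_\theta(F)$ is $\delta$-Lipschitz.

In case (B), fix $n\ge1$ and $f\in C_c^\infty(\R^n)$, and let
\begin{equation}\label{eq:F}
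F(x):=\frac1K\sum_{i=1}^{K-n}f(x_{i+1}-x_i,\dots,x_{i+n}-x_{i+n-1}).
\end{equation}
Then $|\frac{\dd}{\dd\theta}\mu_\theta(F)|\lesssim K^{-1/10}$ for all large $K$.
\end{thm}

We use two classical inequalities.

\emph{Holley--Preston inequality} \cite{Pr,KR}. If two probability densities on $\R^K$ satisfy $p(x)p'(x')\le p(x\wedge x')p'(x\vee x')$ for all $x,x'$, then $\int Fp\le\int Fp'$ for every bounded increasing $F$.

\emph{Brascamp--Lieb inequality} \cite{BL}. If $H$ has a positive definite Hessian on an open convex set, then under the probability measure proportional to $e^{-H}$ on this set we have $\Var F\le\E\langle\nabla F,(\nabla^2H)^{-1}\nabla F\rangle$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}, case (E)]
We first show that $\mu_y(F)\le\mu_{y'}(F)$ if $y\le y'$ coordinatewise. Let $x,x'$ be points at which the densities of $\mu_y,\mu_{y'}$, respectively, are positive. Then the same holds for $x\wedge x'$ and $x\vee x'$. We check the Holley--Preston condition factor by factor.

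The factor of a pair $j<k$ is unchanged unless $x_j-x_j'$ and $x_k-x_k'$ have opposite signs. If, say, $x_j>x_j'$ and $x_k<x_k'$, then
\[
(x_j'-x_k)(x_j-x_k')-(x_j-x_k)(x_j'-x_k')=(x_j-x_j')(x_k'-x_k)>0 .
\]
The one-body factor of $j$ is unchanged unless $x_j>x_j'$. In that case the required inequality is $\int_{x_j'}^{x_j}(r_y-r_{y'})\ge0$, which holds because each term of \eqref{eq:redge} decreases in $y_k$. This proves the monotonicity.

Now $y(\theta)\le y(\theta')+h$ with $h=\delta|\theta-\theta'|$, and $\mu_{y(\theta')+h}$ is the translate of $\mu_{\theta'}$ by $h$. Hence $\mu_\theta(F)\le\mu_{\theta'}(F)+h$, and we may exchange $\theta$ and $\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}, case (B)]
Write $r=r_{y(\theta)}$ and $U=U_{y(\theta)}$. For $x\in(0,L)$ put $d:=\min(x,L-x)$. We claim that
\begin{equation}\label{eq:rbounds}
r'(x)\gtrsim\frac1{d+K^\eps},\qquad|\dot r(x)|\lesssim\frac{K^{5\eps}}{1+d}.
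\end{equation}
For $k\notin[0,K+1]$ let $j\ge1$ be the distance from $k$ to $[0,K+1]$. By (i)--(iii),
\begin{equation}\label{eq:dist}
K^{-2\eps}j\lesssim\operatorname{dist}(y_k,[0,L])\lesssim j+K^\eps .
\end{equation}
The first bound in \eqref{eq:rbounds} follows by keeping in $r'$ only the indices with $j\le d+K^\eps$ on the side nearer to $x$.

For the second bound, (i) and (ii) give $\dot y_0=\dot y_{K+1}=0$, $|\dot a|\lesssim K^{\eps-1}$ and $\dot y_k=\dot ak+O((K+|k|)^\eps)$. Therefore
\[
\dot r(x)=-\dot a\sum_{|k|>3K}\frac{k}{(y_k-x)^2}+O\Big(\sum_{k\notin[0,K+1]}\frac{(K+|k|)^\eps}{(y_k-x)^2}\Big),
\]
where the first sum is taken symmetrically. Its terms equal $1/(a^2k)+O((K+|k|^\eps)/k^2)$, so it converges uniformly and is $O(1)$. In the second sum $|y_k-x|\gtrsim K^{-2\eps}(d+j)$ by \eqref{eq:dist}, so this sum is $O(K^{5\eps}/(1+d))$. This proves \eqref{eq:rbounds}.

By (i), all the measures $\mu_\theta$ live on the same simplex, and $\dot U$ is bounded by \eqref{eq:rbounds}. Hence for every bounded $G$,
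\begin{equation}\label{eq:der}
\frac{\dd}{\dd\theta}\mu_\theta(G)=-\beta\Cov_\theta(G,V),\qquad V:=\sum_j\dot U(x_j).
\end{equation}
The Hessian of $H=H_{y(\theta)}$ is
\begin{equation}\label{eq:hess}
\langle u,\nabla^2H\,u\rangle=\beta\sum_{j<k}\frac{(u_j-u_k)^2}{(x_j-x_k)^2}+\beta\sum_jr'(x_j)u_j^2 .
\end{equation}
From \eqref{eq:rbounds} and $\psi\ge\sqrt K/(\sqrt K+d)\ge1/(1+d)$ we get
\[
\frac{\dot r^2}{r'}\lesssim K^{11\eps}\psi,\qquad
\frac{(\psi')^2}{r'}\lesssim\frac{K(d+K^\eps)}{(\sqrt K+d)^4}\lesssim K^{-1/2}\psi .
\]
Keeping only the second sum in \eqref{eq:hess}, the Brascamp--Lieb inequality yields
\[
\Var_\theta V\lesssim K^{11\eps}\mu_\theta(S),\qquad\Var_\theta S\lesssim K^{-1/2}\mu_\theta(S).
\]
So \eqref{eq:der} gives $|\frac{\dd}{\dd\theta}\mu_\theta(S)|\lesssim K^{11\eps/2-1/4}\mu_\theta(S)$. By Gronwall's inequality the initial bound on $S$ propagates along the path. Thus $\mu_\theta(S)\lesssim K^{2/3}$ and $\Var_\theta V\lesssim K^{2/3+11\eps}$ for all $\theta$.

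Finally, $f$ has compact support, so only bounded gaps contribute to $\nabla F$. Hence
\[
|\langle\nabla F,u\rangle|\lesssim\frac1K\sum_{i<K}\frac{|u_{i+1}-u_i|}{x_{i+1}-x_i}\lesssim K^{-1/2}\langle u,\nabla^2H\,u\rangle^{1/2},
\]
and the Brascamp--Lieb inequality gives $\Var_\theta F\lesssim1/K$. By \eqref{eq:der}, $|\frac{\dd}{\dd\theta}\mu_\theta(F)|\lesssim K^{-1/6+11\eps/2}\le K^{-1/10}$.
\end{proof}

\section{Analysis of the hierarchy}\label{sec:hier}

Throughout this section $s$ solves the bulk or the edge hierarchy, and $\xi$ is its configuration of poles.

\subsection{Local law and rigidity}

\begin{prop}\label{prop:ll}
For all $q\ge2$ and all $w$ with $\eta:=\im w>0$,
\begin{equation}\label{eq:ll}
\|s(w)-m(w)\|_q\lesssim\frac{\sqrt q}{\eta},\qquad\|s'(w)-m'(w)\|_q\lesssim\frac{\sqrt q}{\eta^2}.
\end{equation}
In the edge case $\xi((0,\infty))<\infty$ almost surely.
\end{prop}

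\begin{proof}
Fix an integer $q\ge1$, and write $\|\cdot\|=\|\cdot\|_{2q}$, $s=s(w)$ and $P:=s^2-Q(w)$. By \eqref{eq:nev} and \eqref{eq:nabla},
\[
|s'(w)|\le\frac{\im s}{\eta},\qquad|\nabla_ws(w)|,\ |\nabla_ws(\bar w)|\le\frac{\im s}{\eta^2}.
\]
We apply \eqref{eq:loop} with $\Phi=P^{q-1}\bar P^q$, which is a polynomial in $s(w)$ and $s(\bar w)$. H\"older's inequality gives
\begin{equation}\label{eq:mom}
\|P\|^{2q}\lesssim\|P\|^{2q-1}\frac{\|\im s\|}{\eta}+q\|P\|^{2q-2}\frac{\|s\|\,\|\im s\|}{\eta^2},
\end{equation}
and therefore $\|P\|^2\lesssim q\eta^{-2}\|s\|\,\|\im s\|$.

Since $P=(s-m)(s+m)$, the smaller of $|s-m|$ and $|s+m|$ is at most $|P|/|m|$. Both $\im s$ and $\im m$ are nonnegative, so in either case
\[
|s|\le|m|+\frac{|P|}{|m|},\qquad|\im s-\im m|\le\frac{|P|}{|m|}.
\]
Thus $\lambda:=\|P\|/|m|$ satisfies $\lambda^2\lesssim q(|m|+\lambda)(\im m+\lambda)/(|m|\eta)^2$. If $|m|\eta\ge C_0\sqrt q$ for a large constant $C_0$, this first gives $\lambda\le|m|$, and then
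\begin{equation}\label{eq:lambda}
\lambda\lesssim\frac{\sqrt q}{\eta}\Big(\frac{\im m}{|m|}\Big)^{1/2}+\frac{q}{|m|\eta^2}\lesssim\frac{\sqrt q}{\eta}.
\end{equation}
If instead $|m|\eta<C_0\sqrt q$, move $w$ vertically up to the point where equality holds. The quantities $\eta\im s$ and $\eta\im m$ increase with $\eta$, and at the new point their norms are $O(\sqrt q)$. Consequently $\Delta:=s-m$ satisfies $\|\im\Delta(w)\|\lesssim\sqrt q/\eta$ in the whole upper half plane.

The Schwarz integral formula on the disc of radius $\eta/2$ around $w$ now gives $\|\Delta'(w)\|\lesssim\sqrt q/\eta^2$. Moreover $|\Delta|\le|P|/\im m$, so \eqref{eq:lambda} shows that $\|\Delta\|\to0$ as $\eta\to\infty$ with $\operatorname{Re}w$ fixed. Integrating $\Delta'$ along the vertical line proves \eqref{eq:ll}.

At the edge, the first bound in \eqref{eq:lambda} with $q=2$ gives $\|\im s(E+\ii)\|_4\lesssim E^{-1/2}$ for large $E$. A particle in $[E,E+1]$ forces $\im s(E+\ii)\ge1/2$, which therefore has probability $O(E^{-2})$. The Borel--Cantelli lemma completes the proof.
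\end{proof}

We label the particles by $x_1\ge x_2\ge\cdots$ at the edge, and by $\cdots\le x_{-1}\le0<x_0\le x_1\le\cdots$ in the bulk.

\begin{lem}\label{lem:rig}
For $R\ge2$ and every interval $I\subset[-R,R]$,
\begin{equation}\label{eq:disc}
\|\xi(I)-\rho(I)\|_q\lesssim\sqrt q\,\log R.
\end{equation}
In the bulk, $\sup_k|x_k-\pi k|(1+|k|)^{-\sigma}$ has finite moments of all orders for every $\sigma>0$. At the edge, $x_k-\gamma_k\to0$ almost surely. In the two cases, almost surely,
\begin{equation}\label{eq:rep}
s(w)=\lim_{n\to\infty}\sum_{|k|\le n}\frac1{x_k-w},\qquad
s(w)=\lim_{n\to\infty}\Big(\sum_{k\le n}\frac1{x_k-w}+\frac2\pi|\gamma_n|^{1/2}\Big),
\end{equation}
respectively.
\end{lem}

\begin{proof}
Let $f$ be a smooth upper or lower approximation of $\mathbf 1_I$ on the scale $1/R$. Then $\|f\|_{L^1}\lesssim R$, $\|f'\|_{L^1}\lesssim1$, $\|f''\|_{L^1}\lesssim R$ and $|\rho(f)-\rho(I)|\lesssim1$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,R]$ and to $0$ beyond $2R$, with $|\chi'|\lesssim1/R$. With $\Delta=(s-m)(x+\ii\eta)$, the Helffer--Sj\"ostrand formula reads
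\[
\xi(f)-\rho(f)=-\frac1\pi\int_0^\infty\!\!\int_\R\Big(\eta\chi(\eta)f''(x)\im\Delta+\chi'(\eta)\im\big[(f+\ii\eta f')\Delta\big]\Big)\dd x\,\dd\eta .
\]
By \eqref{eq:ll}, the second term and the part $\eta\le1/R$ of the first term have $L^q$ norm $O(\sqrt q)$. In the remaining part we integrate by parts in $x$ and use the bound on $\Delta'$, which gives $O(\sqrt q\log R)$. This proves \eqref{eq:disc}.

For integer $R$, rounding the endpoints of $I$ to $R^{-1}\Z$ changes $\rho(I)$ by $O(1)$ and leaves $O(R^4)$ intervals. A union bound with large $q$ shows that, for every $\sigma\in(0,1/2)$, the random variable
\begin{equation}\label{eq:sup}
\sup_{R\ge2}R^{-\sigma}\sup_{I\subset[-R,R]}|\xi(I)-\rho(I)|
\end{equation}
has finite moments of all orders. Taking $I$ between $0$ and $x_k$ gives the claim in the bulk. At the edge $\rho([\gamma_k,0])=k$ and $\xi((0,\infty))<\infty$, so $x_k-\gamma_k=O(|\gamma_k|^{\sigma-1/2})$ almost surely.

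Let $\tilde s$ be the right-hand side of \eqref{eq:rep}. We have $m(w)=\lim_R\int_{-R}^R\rho(\dd x)/(x-w)$ in the bulk, and the same holds with the additional term $\frac2\pi\sqrt R$ at the edge. By \eqref{eq:sup}, cutting off by label or by position gives the same limit, and
\begin{equation}\label{eq:rep2}
\tilde s(w)-m(w)=\lim_{R\to\infty}\int_{-R}^R\frac{(\xi-\rho)(\dd x)}{x-w}=\int_\R\frac{D(x)}{(x-w)^2}\dd x .
\end{equation}
Here $D(x)=O(1+|x|^\sigma)$ is a distribution function of $\xi-\rho$. So $(\tilde s-m)(\ii\eta)\to0$ as $\eta\to\infty$, and by \eqref{eq:ll} the same is true for $s-m$ in probability. Since $s-\tilde s$ is affine by \eqref{eq:nev}, it vanishes.
\end{proof}

\subsection{Conditional laws}

\begin{prop}\label{prop:dlr}
Almost surely $\xi$ has no multiple points. For every $K$, the conditional law of $(x_1,\dots,x_K)$ given the other labelled particles $y=(x_k)_{k\notin[1,K]}$ is $\mu_y$.
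\end{prop}

\begin{proof}
Fix a bounded open interval $J$, and let $\mathcal F_J$ be generated by $\xi|_{J^c}$ and $\xi(J)$. Put $r(w):=s(w)-\sum_{x_j\in J}(x_j-w)^{-1}$. This function is holomorphic across $J$, and it is $\mathcal F_J$-measurable by \eqref{eq:rep2}. In Steps 1--3, sums over particles run over those in $J$.

\emph{Step 1: Integration by parts.}
For $f\in C_c^\infty(\R)$ let $\tilde f$ be a compactly supported almost analytic extension with $\bar\partial\tilde f=O(|\im w|^3)$. Then
\[
f(x)=\frac1\pi\int\frac{\bar\partial\tilde f(w)}{x-w}\dd^2w,\qquad\xi(f)=\frac1\pi\int\bar\partial\tilde f(w)s(w)\,\dd^2w .
\]
Let $v\in C_c^\infty(J)$, with $\tilde v$ supported over $J$. We integrate \eqref{eq:loop} against $\bar\partial\tilde v(w)/\pi$ and against functions $\bar\partial\tilde f_j(w_j)/\pi$. Fubini's theorem applies by \eqref{eq:ll} and the bound $|\nabla_ws(w')|\le|\im s(w')|/|\im w\,\im w'|$.

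Under this integration $\nabla_w$ becomes the derivation $\nabla_v$ given by $\nabla_v\xi(f)=\xi(vf')$. In $A(w)$ the holomorphic terms disappear, and
\[
\frac{r(w)}{x-w}\mapsto v(x)r(x),\qquad\frac1{(x-w)(x'-w)}\mapsto-\frac{v(x)-v(x')}{x-x'},
\]
where the quotient means $v'(x)$ if $x=x'$. We obtain, for every polynomial $\Phi$ in smooth linear statistics,
\begin{equation}\label{eq:ibp}
\E\big[\nabla_v\Phi+\Phi B_v\big]=0,\qquad
B_v:=\sum_jv'(x_j)+\beta\sum_{j<k}\frac{v(x_j)-v(x_k)}{x_j-x_k}-\beta\sum_jv(x_j)r(x_j).
\end{equation}
The variable $B_v$ is an integral of $A$, so it has finite moments of all orders.

\emph{Step 2: Conditioning.}
Take $\Phi=G\Psi$, where $G$ is a polynomial in statistics $\xi(f)$ with $f\in C_c^\infty(J)$, and $\Psi$ is a polynomial in statistics $\xi(f)$ with $f$ constant on the support of $v$. Then $\nabla_v\Psi=0$, so $\nabla_vG+GB_v$ is orthogonal to all such $\Psi$. Linear statistics have exponential moments by \eqref{eq:disc}. Hence these $\Psi$ are dense in the $L^2$ space of the $\sigma$-algebra that they generate, which contains $\mathcal F_J$. Therefore $\E[\nabla_vG+GB_v\,|\,\mathcal F_J]=0$.

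Let $n=\xi(J)$, and let $\mu$ be the conditional law of the particles in $J$, viewed as a symmetric measure on $J^n$. The admissible $G$ include the symmetrizations of $f_1\otimes\dots\otimes f_n$. Using countable dense families of test functions and the symmetry of $\mu$, we find that almost surely
\begin{equation}\label{eq:ibp2}
\int\Big(\sum_jv(x_j)\partial_jG+GB_v\Big)\dd\mu=0\qquad\text{for all }v\in C_c^\infty(J),\ G\in C_c^\infty(J^n).
\end{equation}

\emph{Step 3: Identification of $\mu$.}
Fix $x^0\in J^n$ and a value $z$ taken by its coordinates. Let $\mathcal I:=\{j:x_j^0=z\}$ and $\ell:=|\mathcal I|$. Let $G$ be supported in a small box around $x^0$. For $j\in\mathcal I$ the function $h_j:=\beta r(x_j)-\beta\sum_{k\notin\mathcal I}(x_j-x_k)^{-1}$ is smooth on this box. We use \eqref{eq:ibp2} with $v(x)=1$ and with $v(x)=x$ near $z$, and with $v=0$ near the other coordinates of $x^0$. This gives
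\begin{gather}
\int\sum_{j\in\mathcal I}(\partial_jG-h_jG)\,\dd\mu=0,\label{eq:v1}\\
\int\Big(\sum_{j\in\mathcal I}x_j(\partial_jG-h_jG)+\Big(\ell+\frac\beta2\ell(\ell-1)\Big)G\Big)\dd\mu=0.\label{eq:vx}
\end{gather}
Let $\bar x$ be the mean of $(x_j)_{j\in\mathcal I}$. Applying \eqref{eq:v1} to $\bar xG$ and subtracting the result from \eqref{eq:vx}, we get
\[
\int\Big(\sum_{j\in\mathcal I}(x_j-\bar x)(\partial_jG-h_jG)+(\ell-1)\Big(1+\frac{\beta\ell}2\Big)G\Big)\dd\mu=0 .
\]
Now replace $G$ by $G\chi(\tau/t)$, where $\tau:=\sum_{j\in\mathcal I}(x_j-\bar x)^2$ and $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. Since $\sum_{j\in\mathcal I}(x_j-\bar x)\partial_j\tau=2\tau$, the sum over $j$ stays bounded and tends to zero pointwise as $t\to0$. Thus $\int_{\tau=0}G\,\dd\mu=0$ if $\ell\ge2$. For each pattern of coincidences, the corresponding set is covered by countably many such boxes. Hence $\mu$ does not charge configurations with multiple points.

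Near a point with distinct coordinates, \eqref{eq:v1} says that $e^H\mu$ has vanishing distributional gradient, where $H=-\beta\sum_{j<k}\log|x_j-x_k|+\beta\sum_j\int^{x_j}r$. The set of ordered $n$-tuples is connected, so $\mu$ has density proportional to $e^{-H}$.

\emph{Step 4: Labels.}
By Lemma~\ref{lem:rig} and Step 3, $y$ is almost surely a deformation. In the bulk take $J=(0,R)$. On the event $\{x_{K+1}<R\}\in\mathcal F_J$, we condition further on the particles in $J$ other than $x_1,\dots,x_K$. This is the same as conditioning on $y$, and by \eqref{eq:rep} the resulting law is $\mu_y$. At the edge take $J=(-R,R)$ and the event $\{x_1<R,\ x_{K+1}>-R\}\in\mathcal F_J$. The same argument shows that the law given $y$ and $\{x_1<R\}$ is $\mu_y(\,\cdot\,|\,x_1<R)$. In both cases we let $R\to\infty$.
\end{proof}

\subsection{Translation invariance}

\begin{prop}\label{prop:stat}
Every solution of the bulk hierarchy is stationary, i.e.\ $s(\cdot+t)$ has the same law as $s$ for all $t\in\R$.
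\end{prop}

\begin{proof}
Let $Z_\eta:=\ii\eta A(\ii\eta)$. Since $A=\kappa s'+(s-\ii)(s+\ii)$, the family $(Z_\eta)_{\eta\ge1}$ is bounded in $L^2$ by \eqref{eq:ll}. Let $Z$ be a weak limit along a sequence $\eta\to\infty$.

Let $\mathcal D$ be the derivation that maps $s^{(l)}(w')$ to $s^{(l+1)}(w')$ for all $l\ge0$. By \eqref{eq:nabla} and \eqref{eq:ll},
\[
w\nabla_ws(w')=\frac{w\,s'(w')}{w-w'}-\frac{w\,(s(w)-s(w'))}{(w-w')^2}\longrightarrow s'(w')\qquad\text{as }w=\ii\eta\to\ii\infty
\]
in every $L^q$, and likewise for the derivatives in $w'$. Multiplying \eqref{eq:loop} by $w$ and passing to the limit gives
\begin{equation}\label{eq:Z}
\E[Z\Phi]=\frac2\beta\,\E[\mathcal D\Phi]
\end{equation}
for every polynomial $\Phi$ in values of $s$ and of its derivatives.

Choose $\Phi=\overline{Z_\eta}=-\ii\eta A(-\ii\eta)$. Since $Q$ is constant, $\mathcal D\Phi=-\ii\eta A'(-\ii\eta)$. This has mean zero, because $\E A(w)=0$ for all $w$ by \eqref{eq:loop}. So $Z$ is orthogonal to every $Z_\eta$, and being their weak limit it vanishes.

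Now \eqref{eq:Z} says that $\E\prod_js(w_j+t)$ does not depend on $t$. The values of $s$ are sub-Gaussian by \eqref{eq:ll}, so these moments determine its law.
\end{proof}

\section{Path construction}\label{sec:path}

We now connect the frozen configurations of two solutions by a path satisfying Assumption~\ref{ass:path}.

\begin{prop}\label{prop:uniq}
Any two solutions of the same hierarchy have the same law.
\end{prop}

\begin{proof}
Take the two solutions to be independent, with particles $(x_k)$ and $(x_k')$. For a given $K$, let $y$ and $y'$ be the deformations from Proposition~\ref{prop:dlr}. By \eqref{eq:rep}, it suffices to show that the two point processes have the same law.

\emph{The edge.}
The segment from $y$ to $y'$ is a path of type (E) with $\delta=\delta_K:=\sup_{k>K}|x_k-x_k'|$. By Lemma~\ref{lem:rig}, $\delta_K\to0$ almost surely. Let $F$ be a bounded, increasing, Lipschitz function of the first $n$ particles. For $K\ge n$, Proposition~\ref{prop:dlr} and Theorem~\ref{thm:flow} give
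\[
|\E F(x)-\E F(x')|\le\E|\mu_y(F)-\mu_{y'}(F)|\lesssim\E\min(\delta_K,1)\longrightarrow0 .
\]
Such functions determine the law of $(x_1,\dots,x_n)$, so the two processes agree.

\emph{The bulk.}
We first fix the endpoints. Let $T$ be the affine map with $Tx_0=0$ and $Tx_{K+1}=L$. It depends only on $y$, so the conditional law of $Tx:=(Tx_1,\dots,Tx_K)$ is $\mu_{Ty}$. By Lemma~\ref{lem:rig}, the event
\[
\mathcal G:=\big\{|x_k-\pi k|\le K^{\eps/4}(1+|k|)^{\eps/4}\text{ for all }k\big\}
\]
has probability $1-O(1/K)$. On $\mathcal G$, for large $K$, the slope of $T$ is $\alpha=1+O(K^{\eps/2-1})$ and $|Tx_k-\alpha\pi k|\le(K+|k|)^\eps$ for all $k$. So $Ty$ satisfies (i) and (ii) of Assumption~\ref{ass:path} with $a=\alpha\pi$.

On $\mathcal G$ we also have $S(Tx)\lesssim\sqrt K\log K$, while always $S\le2K$. Hence $\E\mu_{Ty}(S)\lesssim\sqrt K\log K$. By Markov's inequality, $\mu_{Ty}(S)\le K^{2/3}$ with probability tending to one.

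For (iii) we pass to a subsequence. The gap $x_0-x_{-1}$ is almost surely positive and does not depend on $K$, so it exceeds $2K^{-\eps}$ with probability tending to one. For the right endpoint put
\[
p_K:=\PP(x_{K+2}-x_{K+1}<2K^{-\eps}),\qquad g(t):=\E\,\#\{i:x_i\in(0,1],\ x_{i+1}-x_i<t\}.
\]
The process is simple, so $g(t)\to0$ as $t\to0$ by dominated convergence. By Proposition~\ref{prop:stat} and Lemma~\ref{lem:rig},
\[
\frac1M\sum_{M\le K<2M}p_K\le7g(2M^{-\eps})+\PP(x_{2M}>7M)\longrightarrow0\qquad\text{as }M\to\infty .
\]
The same holds for the analogous numbers $p_K'$ of the second solution. So there is a sequence $K\to\infty$ along which $p_K+p_K'\to0$. From now on $K$ belongs to this sequence.

Define $T'$ for the second solution in the same way. Conditions (i)--(iii) are convex in $(y,a)$. Therefore, with probability tending to one, the segment from $Ty$ to $T'y'$ is a path of type (B). Let $F$ be as in \eqref{eq:F}. It is bounded, and $F(Tx)-F(x)=O(K^{\eps/2-1})$ on $\mathcal G$. Theorem~\ref{thm:flow} gives
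\begin{equation}\label{eq:FF}
|\E F(x)-\E F(x')|\le\E|\mu_{Ty}(F)-\mu_{T'y'}(F)|+o(1)=o(1).
\end{equation}

It remains to remove the averaging in $F$. By stationarity, the intensity measure of the points
\[
(x_i,\ x_{i+1}-x_i,\ \dots,\ x_{i+n}-x_{i+n-1}),\qquad i\in\Z,
\]
has the form $\dd x\otimes\nu_n$ for a finite measure $\nu_n$ on $\R^n$. Replace the range $1\le i\le K-n$ in \eqref{eq:F} by $\{i:x_i\in(0,\pi K]\}$. By \eqref{eq:disc} this changes $O(\log K)$ terms in expectation, so $\E F(x)\to\pi\nu_n(f)$. Hence \eqref{eq:FF} shows that the two solutions have the same $\nu_n$ for every $n$.

For $t\in\R$ and bounded measurable $h$, the expectation of $h$ at the first $n$ particles to the right of $t$ is
\[
\E\sum_i\mathbf 1(x_i\le t<x_{i+1})\,h(x_{i+1},\dots,x_{i+n}),
\]
which is determined by $\nu_n$. So the two processes have the same law on $(t,\infty)$ for every $t$, and hence on $\R$.
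\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:conv}}

We first show that every sequence $s_N$ as in Corollary~\ref{cor:conv} converges in law to a solution of the hierarchy. After conditioning on $\Omega_N$ we may drop the indicators. Fix $w$ and $q$, and repeat the derivation of \eqref{eq:mom} with \eqref{eq:approx} in place of \eqref{eq:loop}. This adds an error $o(1)(1+\E|s_N(w)|^{4q})$. Since $|s_N|^2\le|P|+|Q|$, we get
\[
\|P\|_{2q}^{2q}\le C_{q,w}\big(1+\|P\|_{2q}^{2q-1/2}\big)+o(1)\|P\|_{2q}^{2q}.
\]
So all moments of $s_N(w)$ are bounded in $N$, locally uniformly in $w$.

Nevanlinna functions with $|s(\ii)|\le R$ form a compact set for locally uniform convergence, so $(s_N)$ is tight. The measure in \eqref{eq:nev} depends continuously on $s$ in the vague topology, and integer-valued measures form a closed set. Hence every limit point is particle-generated. By uniform integrability it satisfies \eqref{eq:loop}. By Proposition~\ref{prop:uniq} the limit point is unique, and it is the same for all such sequences. In particular, the poles of $s_N$ converge in law to the poles of the unique solution.

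It remains to exhibit one such sequence and to identify its limit. Let $x_1,\dots,x_N$ have density proportional to
\[
\prod_{j<k}|x_j-x_k|^\beta\exp\Big(-\frac{\beta}{4t}\sum_j(x_j-E)^2\Big),\qquad\text{and put}\quad s_N(w):=\frac{w-E}{2t}+\sum_j\frac1{x_j-w}.
\]
Integration by parts along the vector field $\sum_j(x_j-w)^{-1}\partial_j$ shows that $s_N$ satisfies \eqref{eq:loop} exactly, with $Q$ replaced by
\[
Q_N(w)=\frac{(w-E)^2}{4t^2}-\frac Nt+\frac{\kappa}{2t}.
\]
For $(t,E)=(N,0)$ we have $Q_N\to-1$, and for $(t,E)=(N^{1/3},-2N^{2/3})$ we have $Q_N(w)\to w$, locally uniformly. So \eqref{eq:approx} holds in both cases, and both hierarchies have a solution.

Write $x_j=E+\sqrt t\,\lambda_j$, so that $(\lambda_j)$ is the Gaussian $\beta$-ensemble with weight $e^{-\beta\lambda^2/4}$. In the first case $x_j=\sqrt N\lambda_j$, and this point process converges to $\Sine$ with intensity $1/\pi$ by \cite[Theorem 1]{VV}. In the second case $x_j=N^{1/6}(\lambda_j-2\sqrt N)$, and this point process converges to $\Airy$ by \cite[Theorem 1.1]{RRV}. This identifies the two solutions and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:conv}. \qed

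\end{document}
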